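\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{fact}[proposition]{Fact}
\def\R{\mathbb{R}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Existence of quasiregular maps]{Existence of quasiregular maps on open manifolds and between nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\subsection{Motivation}

This paper is about the existence problem for quasiregular maps. Let $M$ and $N$ be connected oriented Riemannian manifolds without boundary, of dimension $n\ge 3$. A continuous map $f\in W^{1,n}_{loc}(M,N)$ is \emph{$K$-quasiregular} (QR) if $|Df|^n\le K J_f$ almost everywhere. It is \emph{quasiconformal} (QC) if, in addition, it is a homeomorphism. For which pairs $(M,N)$ is there a nonconstant QR map? We answer this question when $N=\R^n$, and when $M$ and $N$ are nilpotent Lie groups.

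The sphere receives nonconstant QR maps from all manifolds. This goes back to J. Alexander \cite{Al} for closed manifolds, and it is due to K. Peltonen \cite{Pe} for open ones, see also \cite{Sau}. These maps have a pole in every other simplex of a triangulation. On open surfaces, poles can be avoided, by the theorem of Behnke and Stein \cite{BS}. In higher dimensions, as far as we know, this had been achieved only for special manifolds, such as the $3$-dimensional Heisenberg group, treated by I. Holopainen and S. Rickman \cite{HR}.

On the negative side, there is no nonconstant QR map from $\R^n$ to a nonabelian nilpotent group, see \cite[Chapter X]{VSC}. The reason is that the source is conformally parabolic and the target is not. This obstruction disappears when the source is nonabelian too. Potential theory still yields Liouville and Picard type theorems in that case, \cite{HR}, \cite{CHS}. They do not tell whether there is a nonconstant QR map between, say, $\mathrm{Heis}^5$ and $\mathrm{Heis}^3\times\R^2$, two groups with the same dimension and the same volume growth. We shall use an obstruction of a different kind, which bears on the Jacobian.

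\subsection{Results}

In this paper, a \emph{nilpotent group} is an oriented simply connected nilpotent Lie group equipped with a left-invariant Riemannian metric.

\begin{theorem}\label{open}
Every noncompact $n$-manifold $M$ as above, complete or not, admits a nonconstant $K$-QR map to $\R^n$, where $K$ depends only on $n$.
\end{theorem}

\begin{theorem}\label{main}
Let $G$ and $H$ be nilpotent groups of dimension $n$. There exists a nonconstant QR map $G\to H$ if and only if one of the following holds.
\begin{enumerate}
\item $H$ is abelian.
\item There is a QC homeomorphism $G\to H$ which is a quasiisometry.
\end{enumerate}
\end{theorem}

In case (2), $G$ and $H$ have isomorphic asymptotic cones \cite{Pa89}, and their Lie algebras have isomorphic cohomology algebras \cite{Sh}, \cite{Sa}, \cite{GK}. Whether quasiisometric nilpotent groups are always isomorphic is a well-known question, which we do not settle. For Carnot groups, the criterion becomes algebraic.

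\begin{corollary}
Let $G$ and $H$ be Carnot groups of the same dimension, with left-invariant Riemannian metrics. There is a nonconstant QR map $G\to H$, for some choice of orientations, if and only if $H$ is abelian or isomorphic to $G$.
\end{corollary}

The maps of case (1) cannot grow slowly.

\begin{theorem}\label{growth}
Let $G$ be a nonabelian nilpotent group and let $F:G\to\R^n$ be a nonconstant $K$-QR map. Then $\sup_{B(e,r)}|F|\ge \exp(cr)$ for all large $r$, where $c=c(G,K)>0$.
\end{theorem}

\subsection{Nonabelian target}\label{nonab}

Balls of radius $r\ge1$ in $G$ have volume comparable to $r^Q$, for some integer $Q$. Identify $G$ with its Lie algebra by the exponential map. Choose a complement $\mathfrak g_i$ of the $(i+1)$-th term of the descending central series in the $i$-th term, and let $\delta_r$ act by $r^i$ on $\mathfrak g_i$.

\begin{fact}[\cite{Pa83}, \cite{Br}, \cite{Pa89}]\label{cone}
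As $r\to\infty$, the group laws $\delta_r^{-1}(\delta_r x\cdot\delta_r y)$ and the distances $r^{-1}d(\delta_r x,\delta_r y)$ converge locally uniformly to the law and to a Carnot-Carath\'eodory distance of a Carnot group $G_\infty$. A Lipschitz map $G_\infty\to H_\infty$ is differentiable almost everywhere. Its differentials are graded homomorphisms, and in particular linear maps.
\end{fact}

The main point is that the energy of a QR map between nonabelian groups is evenly spread.

\begin{proposition}\label{density}
Let $G$ and $H$ be nonabelian. For every $K$, there are constants $C$ and $R$ such that every nonconstant $K$-QR map $f:G\to H$ satisfies
\begin{enumerate}
\item $d(f(x),f(y))\le C(d(x,y)+1)$ for all $x,y\in G$,
\item $C^{-1}r^Q\le\int_{B(x,r)}|Df|^n\le Cr^Q$ for all $x\in G$ and $r\ge R$.
\end{enumerate}
\end{proposition}

Let us deduce Theorem \ref{main}. Condition (2) is clearly sufficient, and so is (1) by Theorem \ref{open}. Conversely, let $H$ be nonabelian and let $f:G\to H$ be a nonconstant QR map. As recalled above, $G$ is nonabelian too.

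By Proposition \ref{density} (1), the maps $\delta_r^{-1}\circ f\circ\delta_r$ subconverge locally uniformly to a Lipschitz map $G_\infty\to H_\infty$. Blow it up at a point of differentiability and extract a diagonal sequence. One gets points $x_k\in G$, numbers $r_k\to\infty$ and a graded homomorphism $\Phi$ such that the translates $f_k(x)=f(x_k)^{-1}f(x_kx)$ satisfy
$$
\delta_{r_k}^{-1}\circ f_k\circ\delta_{r_k}\to\Phi\quad\text{locally uniformly}.
$$

Let $\xi:H\to\R$ be a homomorphism with $|d\xi|=1$. The left-invariant $(n-1)$-form $*d\xi$ is closed, since $H$ is unimodular, and $d\xi\wedge *d\xi$ is the volume form. Let $\varphi\ge0$ be $\frac1r$-Lipschitz, equal to $1$ on $B(e,r)$ and to $0$ outside $B(e,2r)$. For $r\ge R$, both bounds of Proposition \ref{density} (2) give
$$
\frac{r^Q}{CK}\le\int\varphi\, J_{f_k}=-\int(\xi\circ f_k)\,d\varphi\wedge f_k^*(*d\xi)\le C'r^{Q-1}\sup_{B(e,2r)}|\xi\circ f_k|.
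$$
Take $r=r_k$. Since $\xi\circ\delta_r=r\xi$, one finds that $\xi\circ\Phi\ne0$. The groups $H$ and $H_\infty$ have the same homomorphisms to $\R$. Hence $\Phi$ is onto the abelianization of $H_\infty$, and therefore onto $H_\infty$. The dimensions being equal, $\Phi$ is a linear isomorphism.

Fix a Euclidean ball $D\subset\mathfrak g$ centered at $0$. There is a neighborhood $D'$ of $0$ in $\mathfrak h$ such that, for large $k$, the restriction of $f_k$ to $\delta_{r_k}D$ has degree $\pm1$ over every point of $\delta_{r_k}D'$. Local indices of QR maps are positive, so these points have exactly one preimage in $\delta_{r_k}D$. In view of Proposition \ref{density} (1), $f_k$ is injective on any given ball once $k$ is large.

A subsequence of $f_k$ converges to a $K$-QR map $f_*$ (Fact \ref{local} below). The last displayed inequality, with $r=R$, shows that $f_*$ is nonconstant. Hence it is injective. By Proposition \ref{density}, disjoint balls of radius $R$ have disjoint images, with volume bounded below and diameter bounded above. So $f_*$ is proper. Being open, it is a QC homeomorphism. Proposition \ref{density} (1), applied to $f_*$ and to $f_*^{-1}$, shows that $f_*$ is a quasiisometry.

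\subsection{Euclidean target}\label{eucl}

We replace $\R^n$ with a piecewise flat model, which underlies Zorich's map and V. Mayer's maps of Latt\`es type \cite{Ma}. Consider the group generated by the reflections in the faces of the column $[0,1]^{n-1}\times[0,\infty)$, and let $\Gamma$ be its orientation preserving subgroup. Then $Y=\R^n/\Gamma$ is the double of the column. The last coordinate $t\ge0$ is called \emph{height}.

Each positive level of the height is a copy of the PL sphere $\Sigma$, the double of $[0,1]^{n-1}$. Each sublevel set $Y_a=\{t\le a\}$, $a>0$, is a PL ball. Let $\beta:\Sigma\to\partial[-1,1]^n$ be an orientation preserving PL homeomorphism. The map $(s,t)\mapsto \exp(t)\beta(s)$, $t\ge1$, extends to a locally bi-Lipschitz QC homeomorphism $Y\to\R^n$.

The linear maps $(s,t)\mapsto(2s,t)$ and $(s,t)\mapsto(2s,2t)$ descend to self-maps $\Psi$ and $P$ of $Y$. They induce the same map $\psi:\Sigma\to\Sigma$ between levels. The differential of $P$ is a similarity almost everywhere, so postcomposing with $P$ does not increase distortion.

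\begin{definition}
A map between oriented piecewise flat spaces of the same dimension is \emph{$C$-controlled} if it is locally $C$-Lipschitz and its Jacobian is at least $1/C$ almost everywhere.

Let $X$ be a compact space of this kind, of dimension $n$, with boundary $S_-\sqcup S_+$. Let $h_\pm:S_\pm\to\Sigma$. A \emph{filling of $X$ from $h_-$ to $h_+$} is a controlled map $X\to Y$ equal to $(h_-,1)$ on $S_-$ and to $(h_+,2)$ on $S_+$.
\end{definition}

Compositions of controlled maps are controlled. A PL reparametrization of the height changes the boundary heights $1<2$ into any two numbers $0<t_-<t_+$, so fillings can be concatenated. Composition with $\Psi$ turns a filling from $h_-$ to $h_+$ into a filling from $\psi\circ h_-$ to $\psi\circ h_+$.

We first cut $M$ into slabs.

\begin{proposition}\label{slice}
Let $M$ be noncompact. After a conformal change of metric, $M$ is $C$-bi-Lipschitz to a simplicial complex $T$ made of unit regular simplices, at most $C$ of which meet at each vertex. Furthermore, there is a proper function $\ell$ from the vertices of $T$ to $\{0,1,2,\ldots\}$ such that
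\begin{enumerate}
\item the values of $\ell$ at adjacent vertices differ by at most $1$,
\item from every vertex $v$ starts an edge path of length at most $C$ along which $\ell=\ell(v)$, except at the last vertex, where $\ell=\ell(v)+1$.
\end{enumerate}
The constant $C$ depends only on $n$.
\end{proposition}

Extend $\ell$ affinely to simplices. For $j\ge0$, set
$$
S_j=\ell^{-1}(j-\tfrac12),\qquad X_j=\ell^{-1}([j-\tfrac12,j+\tfrac12]).
$$

\begin{proposition}\label{fill}
There are maps $h_j:S_j\to\Sigma$ and constants $q\ge1$ and $C$, depending only on $n$, such that every $X_j$ has a $C$-controlled filling from $h_j$ to $\psi^q\circ h_{j+1}$.
\end{proposition}

Let $F_j$ be this filling, with boundary heights changed to $1$ and $2^q$. On $S_{j+1}$, one has $F_j=P^q\circ F_{j+1}$. Therefore the formula
$$
f=P^{qj}\circ F_j\quad\text{on }X_j
$$
defines a locally Lipschitz map $M\to Y$, with positive Jacobian and with distortion bounded in terms of $n$. Composing with the homeomorphism $Y\to\R^n$ yields Theorem \ref{open}.

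\subsection{Organization of the paper}

It remains to prove the three propositions above.
\begin{itemize}
\item Proposition \ref{density} is proved in Section \ref{energy}, together with Theorem \ref{growth}.
\item The slabs of Proposition \ref{slice} are constructed in Section \ref{slicing}.
\item Proposition \ref{fill} is obtained in Section \ref{poles}, by pushing the poles of an Alexander map out of each slab.
\end{itemize}

\section{Energy of QR maps on nilpotent groups}\label{energy}

In this section, constants depend only on $G$, $H$ and $K$.

\subsection{Local theory}

\begin{fact}[\cite{Ri}]\label{local}
\begin{enumerate}
\item Nonconstant QR maps are open and discrete, with positive local indices. The inverse of a QC map is QC.
\item A locally bounded sequence of $K$-QR maps to $\R^n$ subconverges locally uniformly to a $K$-QR map. If the maps are injective, the limit is injective or constant.
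\item A $K$-QR map $F$ from a ball $B(x,2)\subset G$ to $\R^n$ satisfies
$$
\int_{B(x,1)}|DF|^n\le C(\osc_{B(x,2)}F)^n,\quad (\osc_{B(x,1)}F)^n\le C\int_{B(x,2)}|DF|^n .
$$
\end{enumerate}
\end{fact}

Bounded subsets of $H$ are bi-Lipschitz to subsets of $\R^n$. Hence (2) holds for maps to $H$, and (3) holds for maps to a ball of given radius in $H$.

\subsection{Averaging along the center}

The Jacobian is a null Lagrangian, so its integral changes little when the map is averaged. On the other hand, averaging along a distorted central direction makes the differential almost degenerate. Weak continuity of wedge products also drives E. Prywes' cohomological obstruction \cite{Pr}. The closest statement we know is that no ergodic Lipschitz map from the Heisenberg group to $\R^3$ has positive asymptotic degree. It appears in \cite{AY}, where the application is credited to K. Hansen.

\begin{proposition}\label{double}
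Let $G$ be nonabelian. There is $R$ such that, for all $x\in G$ and $r>0$, every $K$-QR map $F:B(x,r+R)\to\R^n$ satisfies
$$
\int_{B(x,r)}|DF|^n\le\frac12\int_{B(x,r+R)}|DF|^n .
$$
\end{proposition}

\begin{proof}
Let $Z$ be a unit vector in the last nonzero term of the descending central series, and let $z_t=\exp(tZ)$. This subgroup is central and distorted: for $\tau\ge1$ and $0\le t\le \tau$,
$$
d(e,z_t)\le\rho:=C\sqrt \tau .
$$
Set $R=\tau+\rho+1$ and $\mathcal E=\int_{B(x,r+R)}|DF|^n$. We may assume that $\mathcal E$ is finite. On $B'=B(x,r+\tau+1)$, define
$$
\bar F(y)=\frac1\tau\int_0^\tau F(yz_t)\,dt .
$$
The norms below are taken in $L^n(B')$.

The maps $y\mapsto yz_t$ are isometries, so $\|D\bar F\|\le \mathcal E^{1/n}$. Integrate $DF$ along the left translates of a shortest path from $e$ to $z_t$. Since Haar measure is right invariant, this gives $\|F(\cdot\,z_t)-F\|\le\rho\, \mathcal E^{1/n}$. As $Z\bar F=(F(\cdot\,z_\tau)-F)/\tau$, it follows that
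$$
\|F-\bar F\|\le\rho\, \mathcal E^{1/n},\qquad \|Z\bar F\|\le\frac\rho \tau\,\mathcal E^{1/n}.
$$
Hadamard's inequality $|J_{\bar F}|\le|Z\bar F|\,|D\bar F|^{n-1}$ yields $\int_{B'}|J_{\bar F}|\le\frac\rho\tau\mathcal E$.

Let $0\le\varphi\le1$ be $\frac1\tau$-Lipschitz, equal to $1$ on $B(x,r)$ and to $0$ outside $B(x,r+\tau)$. Write
$$
(J_F-J_{\bar F})\,\mathrm{vol}=\sum_{i=1}^n d\bar F_1\wedge\cdots\wedge d\bar F_{i-1}\wedge d(F_i-\bar F_i)\wedge dF_{i+1}\wedge\cdots\wedge dF_n .
$$
Integrating by parts in each term and using H\"older's inequality, one gets $|\int\varphi\,(J_F-J_{\bar F})|\le n\frac\rho\tau\mathcal E$. Therefore
$$
\int_{B(x,r)}|DF|^n\le K\int\varphi\, J_F\le\frac{K(n+1)C}{\sqrt \tau}\,\mathcal E ,
$$
and it suffices to take $\tau$ large enough.
\end{proof}

\subsection{Proof of Theorem \ref{growth}}

If $F:G\to\R^n$ is nonconstant, Proposition \ref{double} provides $a>0$ such that $\int_{B(e,r)}|DF|^n\ge a\,2^{r/R}$ for large $r$. By Fact \ref{local} (3), this integral is at most $Cr^Q\sup_{B(e,r+2)}|F|^n$. The theorem follows.

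\begin{remark}
Exponential growth does occur. The group $\mathrm{Heis}^3$ covers the mapping torus of a unipotent automorphism of $T^2$. Dividing the fibers by $\pm1$, one gets the mapping torus of an orientation preserving PL homeomorphism of $S^2$, which is $S^2\times S^1$. This branched covering lifts to a Lipschitz QR map from $\mathrm{Heis}^3$ to $S^2\times\R$, which is conformal to $\R^3\setminus\{0\}$.
\end{remark}

\subsection{Green's function}

\begin{fact}\label{green}
Let $H$ be a nonabelian nilpotent group.
\begin{enumerate}
\item Every QR map $\R^n\to H$ is constant. There is a continuous $n$-superharmonic function $g:H\to(0,+\infty]$ which is infinite exactly at $e$, see \cite[Chapter X]{VSC} and \cite{Ho}.
\item For every nonconstant $K$-QR map $f:G\to H$, and all $x\in G$, $r>0$,
$$
\inf_{B(x,r/2)}g\circ f\le C\inf_{B(x,r)}g\circ f .
$$
\end{enumerate}
\end{fact}

Item (2) is a consequence of the weak Harnack inequality. Indeed, the truncations of $g\circ f$ are supersolutions of an equation of $n$-Laplace type whose structure constants depend only on $n$ and $K$, \cite[Chapter 14]{HKM}. Since $G$ is doubling and satisfies a Poincar\'e inequality at all scales, the weak Harnack inequality holds on all balls with the same constant, \cite{CHS}, \cite{KS}.

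\subsection{Upper bound}

We use Zalcman's rescaling argument, which R. Miniowitz adapted to QR maps in \cite{Mi}.

\begin{lemma}\label{upper}
Let $H$ be nonabelian. There is $r_0>0$ such that every $K$-QR map $f:G\to H$ sends every ball $B(x,r_0)$ into $\bar B(f(x),1)$.
\end{lemma}

\begin{proof}
Let $r_f(x)$ be the largest $r\le1$ such that $f(B(x,r))\subset\bar B(f(x),1)$. By continuity of $f$, this function is locally bounded away from $0$. Assume that $r_k:=r_{f_k}(x_k)\to0$ for some maps $f_k$ and points $x_k$.

If $r_{f_k}<r_k/2$ at some point of $B(x_k,kr_k)$, replace $x_k$ with this point, and repeat. The total displacement is finite, so the process stops. We may therefore assume that $r_{f_k}\ge r_k/2$ on $B(x_k,kr_k)$.

Then the maps $v\mapsto f_k(x_k)^{-1}f_k(x_k\exp(r_kv))$ from $\mathfrak g$ to $H$ are locally uniformly bounded, and the rescaled metrics on $\mathfrak g$ converge to the Euclidean one. A subsequence converges to a QR map $\R^n\to H$. It sends $0$ to $e$, and some unit vector to a point at distance $1$ from $e$. This contradicts Fact \ref{green} (1).
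\end{proof}

\subsection{Lower bound}

\begin{lemma}\label{lower}
Let $G$ and $H$ be nonabelian. There is $R_0$ such that no nonconstant $K$-QR map $f:G\to H$ sends a ball $B(x,R_0)$ into $B(f(x),1)$.
\end{lemma}

\begin{proof}
One may assume that $x=e$ and $f(e)=e$. Suppose that $f(B(e,r))\subset B(e,1)$ for some $r\ge8$. In exponential coordinates, $f$ is a QR map from $B(e,r)$ to $\R^n$, with uniform bounds on its size and on its distortion. By Fact \ref{local} (3), its energy on $B(e,r-2)$ is at most $Cr^Q$. By Proposition \ref{double}, its energy on $B(e,r/2+2)$ is at most $Cr^Q2^{-r/(2R)}$. By Fact \ref{local} (3) again,
$$
f(B(e,r/2))\subset B(e,\epsilon(r)),
$$
where $\epsilon(r)$ does not depend on $f$ and tends to $0$ as $r\to\infty$.

Since $f$ is nonconstant, there is a largest such $r$. Some point of $\bar B(e,r)$ is then sent to the unit sphere of $H$. Fact \ref{green} (2) gives
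$$
\inf_{B(e,\epsilon(r))}g\le\inf_{B(e,r/2)}g\circ f\le C\max_{d(e,y)=1}g(y).
$$
The left hand side tends to $+\infty$ with $r$. So $r$ is bounded independently of $f$.
\end{proof}

\subsection{Proof of Proposition \ref{density}}

Item (1) follows from Lemma \ref{upper}. Thus $f$ sends balls of radius $2$ to balls of bounded radius, and Fact \ref{local} (3) applies with uniform constants. It bounds the energy of unit balls from above. Combined with Lemma \ref{lower}, it bounds the energy of balls of radius $R_0+2$ from below. For large $r$, a ball of radius $r$ is covered by $Cr^Q$ unit balls, and it contains $C^{-1}r^Q$ disjoint balls of radius $R_0+2$. Item (2) follows.

\section{Slicing open manifolds}\label{slicing}

From now on, the positive constants $c$ and $C$ depend only on $n$.

\subsection{An exhaustion with a uniform slope}

The \emph{slope} of a function $u$ at $x$ is $\limsup_{y\to x}(u(y)-u(x))/d(x,y)$.

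\begin{lemma}\label{phi}
Let $M$ be noncompact. Its conformal class contains a complete metric with sectional curvature in $[-1,1]$ and injectivity radius at least $c$, for which there is a proper $C$-Lipschitz function $\phi\ge0$ such that
$$
\forall x\in M,\quad \max_{\bar B(x,1)}\phi\ge\phi(x)+c .
$$
\end{lemma}

\begin{proof}
Let $u>0$ be a proper Morse function without local maxima, \cite{Ph}. Near a critical point $p$, write $u=u(p)+\mathsf q(v)$, where $v=(x,y)$ and $\mathsf q(v)=|x|^2-|y|^2$. There is at least one $x$ coordinate. After composing $u$ with a diffeomorphism supported near $p$, one may assume that these coordinates are orthonormal at $p$.

Choose $r=r(p)$ so small that the metric is almost Euclidean on $\{|v|\le2r\}$. On this ball, replace $u$ with
$$
u(p)+\max(|v|^2,r|v|)\,\mathsf q(v/|v|).
$$
This function is $Cr$-Lipschitz on the ball, and its slope is at least $cr$ at every point. To see the latter, move radially where $|\mathsf q(v/|v|)|\ge\frac12$, move tangentially to the sphere elsewhere, and move along an $x$ axis at $p$.

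Rescale lengths by a smooth positive function which is comparable to $r(p)$ on these balls and to $|\nabla u|$ elsewhere. In the resulting metric $\gamma$, the function $u$ is $C$-Lipschitz with slope at least $c$. If the radii are small enough, the values of $u$ on the balls lie in a discrete family of disjoint compact intervals.

Take a locally finite smooth partition of unity $(\chi_i)$ on $\R$, by compactly supported functions which are constant on each of these intervals. Let $\mu=\sum a_i\chi_i$, with $a_i>0$. Then $\mu\circ u$ is smooth. By taking the $a_i$ small, one makes $\mu\circ u$ and its first two derivatives smaller than any given positive continuous function on $M$. The metric $(\mu\circ u)^{-2}\gamma$ then has curvature in $[-1,1]$, and its unit balls are almost Euclidean.

In this metric, $\phi=\int_0^u ds/\mu(s)$ is proper and $C$-Lipschitz, with slope at least $c$. In particular the metric is complete, and its injectivity radius is bounded below by \cite{CGT}. Finally, $\phi-\frac c2d(x,\cdot)$ has no local maximum. So its maximum on $\bar B(x,1)$ is attained at distance $1$ from $x$, which gives the last assertion.
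\end{proof}

\subsection{Proof of Proposition \ref{slice}}

\begin{fact}[\cite{BDG}, \cite{Bo}]
A complete Riemannian $n$-manifold with sectional curvature in $[-1,1]$ and injectivity radius at least $i_0$ is $L$-bi-Lipschitz to a simplicial complex made of unit regular simplices, at most $L$ of which meet at each vertex. Here $L=L(n,i_0)$.
\end{fact}

Let $T$ be such a complex for the metric of Lemma \ref{phi}. Starting from a vertex $v$, apply the last inequality of that lemma repeatedly. Move the resulting points to nearest vertices and join consecutive ones by shortest edge paths. One gets an infinite edge path $\gamma_v$, starting at $v$, such that
$$
\phi(\gamma_v(m'))-\phi(\gamma_v(m))\ge c(m'-m)-C\quad\text{for all }m'\ge m\ge0 .
$$

For a vertex $w$, set $\tilde\phi(w)=\max\{\phi(v)\,;\,w\in\gamma_v\}$. Then $\phi\le\tilde\phi\le\phi+C$. Let $\ell=\lfloor\tilde\phi/C'\rfloor$, where $C'$ bounds the variation of $\tilde\phi$ along edges. This function is proper and satisfies (1).

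Given $w$, choose $v$ such that $w\in\gamma_v$ and $\tilde\phi(w)=\phi(v)$. All along $\gamma_v$, one has $\tilde\phi\ge\tilde\phi(w)$. Moreover $\tilde\phi$ exceeds $\tilde\phi(w)+C'$ within a bounded number of steps after $w$. This proves (2).

\subsection{Collars}\label{collars}

A simplex which meets $S_j$ is the join of a face of level $j-1$ and a face of level $j$. Join coordinates give a $C$-bi-Lipschitz identification of $\ell^{-1}([j-\frac34,j-\frac14])$ with $S_j\times[0,1]$. Therefore attaching a bounded number of unit collars to the boundary of $X_j$ produces a space which is $C$-bi-Lipschitz to $X_j$, by a map which is the obvious one on the boundary.

\section{Removing poles}\label{poles}

\subsection{PL balls}

\begin{fact}[\cite{RS}, Chapter 3]\label{pl}
All objects in this statement are PL.
\begin{enumerate}
\item A homeomorphism between boundaries of balls extends to the balls. The closure of the complement of an $n$-ball in an $n$-sphere is a ball.
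\item Two orientation preserving embeddings of an $n$-ball into the interior of an $n$-ball differ by a homeomorphism which fixes the boundary.
\item If two $n$-balls $B$ and $V$, in the interior of an $n$-manifold, intersect in a boundary $(n-1)$-disc, then $B\cup V$ is a ball. There is an ambient homeomorphism, supported in any given neighborhood of $V$, which maps $B$ onto $B\cup V$.
\end{enumerate}
\end{fact}

\subsection{Bubbles}

Each pole will be traded for one extra sheet of the boundary map. Such sheets, and their organization along trees, are familiar from the constructions of S. Rickman \cite{Ri85}, D. Drasin and P. Pankka \cite{DP}, and P. Pankka and J.-M. Wu \cite{PW}.

\begin{definition}
Let $E\subset\Sigma$ be a PL $(n-1)$-disc. A \emph{bubble} on $E$ is an orientation preserving PL map $w:\Sigma\to\Sigma$, equal to the identity outside $E$, which is a double covering branched over the boundary of an unknotted $(n-2)$-disc $\Lambda\subset\Int E$.
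\end{definition}

\begin{lemma}\label{bubble}
Let $w$ be a bubble on $E$. Then $\Sigma\times[1,2]$ admits
\begin{enumerate}
\item a filling from the identity to $w$, equal to the inclusion outside $E\times[1,2]$,
\item a filling from $w$ to $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Slit $\Sigma\times[1,2]$, and a separate copy of the ball $Y_2$, along $\Lambda\times[\frac32,2]$. Glue them crosswise. The resulting space maps to $Y$ in an obvious way. On the inner boundary, this map is the identity. On the outer boundary, it is the double covering of $\Sigma$ branched over $\partial\Lambda$. So it can be identified with $w$, in such a way that the first copy of $\Sigma\setminus E$ is identified with itself.

Remove the first copy of $(\Sigma\setminus E)\times[1,2]$. What remains consists of two balls glued along a boundary disc: the double cover of $E\times[1,2]$ branched over an unknotted proper disc, and the rest of $Y_2$. Hence it is a ball. Its boundary has just been identified with that of $E\times[1,2]$, and Fact \ref{pl} (1) extends this identification.

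(2) The point $(\frac12,\frac12,\frac14,\ldots,\frac14,1)$ has trivial stabilizer in $\Gamma$. The stabilizer of its image under $(s,t)\mapsto(2s,t)$ is generated by a half-turn. So there are small PL balls $D,D'\subset\Int Y_2$ such that $\Psi:D\to D'$ is a double covering branched over an unknotted proper disc.

Consequently $w=b\circ\Psi\circ a$ for some orientation preserving PL homeomorphisms $a:\partial Y_1\to\partial D$ and $b:\partial D'\to\partial Y_1$. By Fact \ref{pl} (1) and (2), $a$ and $b$ extend to homeomorphisms of $Y_2$ which fix its boundary. The restriction of $b\circ\Psi\circ a$ to $\Sigma\times[1,2]$ is the required filling.
\end{proof}

\begin{corollary}\label{convert}
Let $h:S\to\Sigma$ be a controlled map such that $h^{-1}(E)$ is a disjoint union of discs, each mapped homeomorphically onto $E$. Let $h'$ be equal to $w\circ h$ on some of these discs and to $h$ elsewhere. Then $S\times[0,1]$ has a filling from $h'$ to $\psi\circ h$, whose constant depends only on $w$ and on the constant of $h$.
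\end{corollary}

\begin{proof}
Consider the map $(x,t)\mapsto(h'(x),t)$ on $S\times[1,2]$. Over the discs on which $h$ was not modified, compose it with the filling of Lemma \ref{bubble} (1). The result is a filling from $h'$ to $w\circ h$. Next, compose $(x,t)\mapsto(h(x),t)$ with the filling of Lemma \ref{bubble} (2). This gives a filling from $w\circ h$ to $\psi\circ h$. Concatenate the two.
\end{proof}

\subsection{Alexander maps}

Fix $j$, and write $X=X_j$, $S_-=S_j$, $S_+=S_{j+1}$. If $S_-$ is empty, everything that concerns it is to be ignored. The simplices of $T$ cut $X$ and $S_\pm$ into convex cells, of finitely many shapes. Let $\hat X$ be obtained by attaching to $X$ the cones over $S_\pm$, with apices $o_\pm$. It is an oriented cell complex in which every $(n-1)$-cell lies in exactly two $n$-cells.

Subdivide $\hat X$ barycentrically, taking as center of a conical cell the midpoint between the apex and the barycenter of the base. Call the $n$-simplices of the subdivision \emph{chambers}. Give the center of each $a$-dimensional cell the color $a$. Let $s_a\sigma$ denote the chamber adjacent to $\sigma$ across the facet which misses color $a$. If $|a-b|\ge2$, then $s_a$ and $s_b$ commute, and the face of $\sigma$ which misses colors $a$ and $b$ lies in exactly four chambers.

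Let $\Delta=[v_0,\ldots,v_n]$ be a regular simplex, and let the sphere $\mathbb S=\Delta_+\cup\Delta_-$ be its double. The \emph{Alexander map} $A:\hat X\to\mathbb S$ sends vertices of color $a$ to $v_a$. It sends each chamber affinely onto $\Delta_+$ or $\Delta_-$, the choice being made so as to preserve orientation. Chambers are called \emph{positive} or \emph{negative} accordingly. Adjacent chambers have opposite signs.

Orient $S_j$ as the boundary of $\{\ell\le j-\frac12\}$, and $\Sigma$ as the boundary of $Y_1$. Identify $\Sigma$, once and for all, with the double of an $(n-1)$-simplex by a PL homeomorphism. We define $h_j:S_j\to\Sigma$ to be the Alexander map of the barycentric subdivision of $S_j$. Both $A$ and $h_j$ are $C$-controlled. Write $h_-=h_j$ and $h_+=h_{j+1}$.

\subsection{A forest of negative chambers}

Join two negative chambers by an edge of \emph{type} $\{a,b\}$ if they are exchanged by $s_as_b$, where $|a-b|\ge2$. A \emph{root} is a negative chamber which contains $o_+$.

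\begin{lemma}\label{forest}
In this graph, every negative chamber is within distance $C$ of a root.
\end{lemma}

\begin{proof}
Every $n$-cell of $X$ contains a vertex $v$ of $T$ of level $j$. The number of $n$-cells containing $v$ is bounded, and they are connected to each other through facets containing $v$. Follow the path of Proposition \ref{slice} (2). After crossing a bounded number of facets inside $X$, one reaches a cell which has a facet in $S_+$.

Conical $n$-cells are adjacent to $n$-cells of $X$, and each cell contains a bounded number of chambers. So every negative chamber is taken to a root by a word in the $s_a$ of bounded length. This length is even.

Since $n\ge3$, the graph on $\{0,\ldots,n\}$ whose edges are the pairs with $|a-b|\ge2$ is connected. The identity $s_as_b=(s_as_{a'})(s_{a'}s_b)$ then expresses every $s_as_b$ as a product of at most $n$ allowed moves.
\end{proof}

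Call \emph{depth} the distance to the set of roots. For each negative chamber of positive depth, choose an edge leading to a \emph{parent}, whose depth is one less. Label this edge by its type and by the depth of the child. Number the possible labels $1,\ldots,q$, in order of nondecreasing depth. By Lemma \ref{forest}, one can use a list of labels which depends only on $n$.

\subsection{Balls in the target}

The following choices are made in $\mathbb S$. They depend only on $n$.

Let $V_0$ be a small homothetic copy of the star of $v_0$, that is, the union of two small corners of $\Delta_+$ and $\Delta_-$. Let $V_-\subset\Int V_0$ be a smaller one. For each label $i$, of type $\{a,b\}$, let $V_i$ be a small conical PL ball about an interior point of the face of $\Delta$ which misses $v_a$ and $v_b$. We take $V_0,\ldots,V_q$ disjoint.

Let $B\subset\Int\Delta_-$ be a PL ball which intersects each of $V_0,\ldots,V_q$ in a boundary disc. A thickened tree with $q+1$ legs will do. One should think of $B$ as a neighborhood of the point at infinity. Each negative chamber contains one copy of $B$, and these copies are the poles to be removed.

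Enlarge the $V_i$ slightly to disjoint concentric balls $V_i^+$, such that each $E_i=\partial B\cap V_i^+$ is a disc. By Fact \ref{pl} (3), there is a PL homeomorphism $g_i$ of $\mathbb S$, supported in $\Int V_i^+$, such that $g_i(B\cup V_i)=B$.

For $i\ge1$, each component of $A^{-1}(V_i^+)$ is a double cover of $V_i^+$, branched over an unknotted disc. It meets exactly two negative chambers. Call it \emph{selected} if these chambers are the ends of a chosen edge of label $i$. For $i=0$, select only the component which contains $o_+$. The same terminology applies to the components of $A^{-1}(V_i)$.

\subsection{Proof of Proposition \ref{fill}}

\subsubsection{First step} The poles are connected to $o_+$.

Let $U_{-1}$ be the selected component of $A^{-1}(V_0)$. Let $U_0$ be the union of $U_{-1}$ and of the copies of $B$ in the roots. For $i\ge1$, form $U_i$ by adding to $U_{i-1}$ one piece for each chosen edge of label $i$. This piece is the union of the corresponding component of $A^{-1}(V_i)$ and of the copy of $B$ in the child.

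Each piece is a ball. Pieces with the same label are disjoint, since a chamber meets only one component of $A^{-1}(V_i^+)$. Labels increase with depth. So the parent's copy of $B$ lies in $U_{i-1}$, whereas the child is neither a root nor an end of a chosen edge of smaller label. Therefore the piece meets $U_{i-1}$ in a single boundary disc, which lies in the parent's copy of $E_i$.

Let $A_i:\hat X\to\mathbb S$ be equal to $g_k\circ A$ on the selected components of $A^{-1}(V_k^+)$, for $0\le k\le i$, and to $A$ elsewhere. It is a $C$-controlled map. On such a component, $U_i$ coincides with $A^{-1}(B\cup V_k)$. Every negative chamber belongs to the forest. Hence
\begin{equation}\label{nopole}
A_i(\partial U_i)\subset\partial B,\qquad A_q^{-1}(B)=U_q .
\end{equation}

\subsubsection{Second step} Removing $U_q$ amounts to removing $U_{-1}$.

By Fact \ref{pl} (3), there is a PL homeomorphism of $\mathbb S$, supported near $B$, which maps $V_0$ onto $V_0\cup B$. Copy it in every root. This gives a homeomorphism $\kappa_0$ of $\hat X$ such that $\kappa_0(U_{-1})=U_0$.

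For $i\ge1$, the four chambers around a selected component form the same configuration for all edges of label $i$. In this configuration, fix a PL homeomorphism, supported near the added piece, which maps the parent's copy of $B$ onto its union with the piece. Copy it for every chosen edge of label $i$. If the support is small enough, the copies have disjoint supports, and each of them meets $U_{i-1}$ only in the parent's copy of $B\cap V_i^+$. This gives a homeomorphism $\kappa_i$ such that $\kappa_i(U_{i-1})=U_i$.

The maps $\kappa_i$ are $C$-bi-Lipschitz. They fix the component $U_-$ of $A^{-1}(V_-)$ which contains $o_-$. The sets $U_-$ and $U_{-1}$ are homothetic copies of the two cones. So
$$
X'=\hat X\setminus\Int(U_-\cup U_{-1})
$$
is $X$ with two collars attached, and we identify its boundary with $S_-\sqcup S_+$. By (\ref{nopole}), the $C$-controlled map
$$
F=A_q\circ\kappa_q\circ\cdots\circ\kappa_0
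$$
sends $X'$ into the ball $\mathbb S\setminus\Int B$.

\subsubsection{Third step} On $S_+$, the map $F$ is $h_+$ with bubbles.

Let $h^{(i)}:S_+\to\partial B$ be the restriction of $A_i\circ\kappa_i\circ\cdots\circ\kappa_0$. Chambers containing $o_\pm$ are cones over the top simplices of the subdivision of $S_\pm$, up to a homothety. Therefore
$$
F|_{S_-}=\beta_-\circ h_-,\qquad h^{(0)}=\beta_+\circ h_+,
$$
where $\beta_-:\Sigma\to\partial V_-$ and $\beta_+:\Sigma\to\partial(\mathbb S\setminus\Int B)$ are PL homeomorphisms which depend only on $n$. They preserve boundary orientations, since $A$ and $A_0\circ\kappa_0$ preserve orientation and send $U_-$ to $V_-$ and $U_{-1}$ to $B$ respectively.

By Fact \ref{pl} (1) and (2), one can identify $\mathbb S\setminus\Int B$ with $Y_2$ so that $\beta_-(s)=(s,1)$ and $\beta_+(s)=(s,2)$. Then $\partial B$ is identified with $\Sigma$, one has $h^{(0)}=h_+$, and $F$ is a filling of $X'$ from $h_-$ to $h^{(q)}$.

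Let $i\ge1$. The preimage of $E_i$ under the restriction of $A_{i-1}$ to $\partial U_{i-1}$ consists of one copy of $E_i$ in each copy of $B$ contained in $U_{i-1}$. Each of them is mapped homeomorphically. On $\partial U_{i-1}$, the maps $A_i\circ\kappa_i$ and $A_{i-1}$ agree, except on the copies of $E_i$ lying in the parents of the edges of label $i$. On each of these, $A_i\circ\kappa_i$ is one and the same map $w_i:E_i\to\partial B$, which depends only on $n$ and $i$. Extend $w_i$ to $\partial B$ by the identity.

Up to $\kappa_i$ and $g_i$, the map $w_i$ is the boundary map of the double covering of $B\cup V_i$ branched over the codimension $2$ face of $\Delta$. The trace of this face on $\partial V_i$ bounds the trace of an adjacent facet of $\Delta$. The latter is an unknotted disc disjoint from $B$, and $g_i$ sends it into $\Int E_i$. So $w_i$ is a bubble on $E_i$, and the pair $h=h^{(i-1)}$, $h'=h^{(i)}$ satisfies the assumptions of Corollary \ref{convert}. By induction, all the maps $h^{(i)}$ are $C$-controlled.

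\subsubsection{Conclusion} Bubbles are converted into powers of $\psi$.

Apply Corollary \ref{convert} and compose with $\Psi^{q-i}$. This gives a $C$-controlled filling of $S_+\times[0,1]$
$$
\text{from}\quad \psi^{q-i}\circ h^{(i)}\quad\text{to}\quad\psi^{q-i+1}\circ h^{(i-1)}.
$$
Concatenate $F$ with these fillings, for $i=q,q-1,\ldots,1$. One obtains a filling from $h_-$ to $\psi^q\circ h_+$, defined on $X$ with $q+2$ collars attached. By Subsection \ref{collars}, it yields a $C$-controlled filling of $X$. This completes the proof of Proposition \ref{fill}, and with it the proofs of Theorems \ref{open} and \ref{main}.

\begin{thebibliography}{HKM}

\bibitem[Al]{Al} J. W. Alexander, \emph{Note on Riemann spaces}, Bull. Amer. Math. Soc. 26 (1920).

\bibitem[AY]{AY} G. Antonelli, R. Young, \emph{Ergodic maps and the cohomology of nilpotent Lie groups}, arXiv:2405.18598.

\bibitem[BS]{BS} H. Behnke, K. Stein, \emph{Entwicklung analytischer Funktionen auf Riemannschen Fl\"achen}, Math. Ann. 120 (1949).

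\bibitem[BDG]{BDG} J.-D. Boissonnat, R. Dyer, A. Ghosh, \emph{Delaunay triangulation of manifolds}, Found. Comput. Math. 18 (2018).

\bibitem[Bo]{Bo} B. Bowditch, \emph{Bilipschitz triangulations of Riemannian manifolds}, preprint (2020).

\bibitem[Br]{Br} E. Breuillard, \emph{Geometry of locally compact groups of polynomial growth and shape of large balls}, Groups Geom. Dyn. 8 (2014).

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem[CHS]{CHS} T. Coulhon, I. Holopainen, L. Saloff-Coste, \emph{Harnack inequality and hyperbolicity for subelliptic $p$-Laplacians with applications to Picard type theorems}, Geom. Funct. Anal. 11 (2001).

\bibitem[DP]{DP} D. Drasin, P. Pankka, \emph{Sharpness of Rickman's Picard theorem in all dimensions}, Acta Math. 214 (2015).

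\bibitem[GK]{GK} T. Gotfredsen, D. Kyed, \emph{Cohomological induction and uniform measure equivalence}, arXiv:1904.03862.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen, O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem[Ho]{Ho} I. Holopainen, \emph{Nonlinear potential theory and quasiregular mappings on Riemannian manifolds}, Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes 74 (1990).

\bibitem[HR]{HR} I. Holopainen, S. Rickman, \emph{Quasiregular mappings of the Heisenberg group}, Math. Ann. 294 (1992).

\bibitem[KS]{KS} J. Kinnunen, N. Shanmugalingam, \emph{Regularity of quasi-minimizers on metric spaces}, Manuscripta Math. 105 (2001).

\bibitem[Ma]{Ma} V. Mayer, \emph{Uniformly quasiregular mappings of Latt\`es type}, Conform. Geom. Dyn. 1 (1997).

\bibitem[Mi]{Mi} R. Miniowitz, \emph{Normal families of quasimeromorphic mappings}, Proc. Amer. Math. Soc. 84 (1982).

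\bibitem[PW]{PW} P. Pankka, J.-M. Wu, \emph{Deformation and quasiregular extension of cubical Alexander maps}, preprint (2019).

\bibitem[Pa1]{Pa83} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem[Pa2]{Pa89} P. Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem[Pe]{Pe} K. Peltonen, \emph{On the existence of quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes 85 (1992).

\bibitem[Ph]{Ph} A. Phillips, \emph{Submersions of open manifolds}, Topology 6 (1967).

\bibitem[Pr]{Pr} E. Prywes, \emph{A bound on the cohomology of quasiregularly elliptic manifolds}, Ann. of Math. 189 (2019).

\bibitem[Ri1]{Ri85} S. Rickman, \emph{The analogue of Picard's theorem for quasiregular mappings in dimension three}, Acta Math. 154 (1985).

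\bibitem[Ri2]{Ri} S. Rickman, \emph{Quasiregular mappings}, Springer, 1993.

\bibitem[RS]{RS} C. Rourke, B. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[Sau]{Sau} E. Saucan, \emph{The existence of quasimeromorphic mappings}, Ann. Acad. Sci. Fenn. Math. 31 (2006).

\bibitem[Sa]{Sa} R. Sauer, \emph{Homological invariants and quasi-isometry}, Geom. Funct. Anal. 16 (2006).

\bibitem[Sh]{Sh} Y. Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. 192 (2004).

\bibitem[VSC]{VSC} N. Varopoulos, L. Saloff-Coste, T. Coulhon, \emph{Analysis and geometry on groups}, Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
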